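\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\partial}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\operatorname{Diam}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\widetilde{\operatorname{SL}_2(\R)}}

\begin{document}

\begin{abstract}
We show that an immortal Ricci flow on a closed $3$-manifold of flat, Nil or Sol type has diameter $O(\sqrt t)$; on the $3$-torus it therefore converges to a flat metric. We also show that the diameter bound can fail for the types $H^2\times\R$ and $\SL$.
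\end{abstract}

\title{Immortal Ricci flows on geometric $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

In \cite{bamler}, Bamler proved that a three-dimensional Ricci flow with surgery, with sufficiently precise cutoff, has finitely many surgeries, and that its curvature is eventually $O(t^{-1})$. Lott \cite{lott} had shown that a flow $(M,g(t))$ with this curvature decay converges to a Thurston geometry, provided that also
\begin{equation} \label{diam}
\diam(M,g(t)) = O(\sqrt t).
\end{equation}
In particular, (\ref{diam}) can only hold if $M$ is geometric. It holds when $M$ is hyperbolic. Whether it holds on the other geometric manifolds was left open; see the questions in \cite[Section 1]{bamler}. A special case is the question whether every immortal Ricci flow on the $3$-torus converges to a flat metric.

We answer the question for each of the five remaining aspherical geometries. The answer is positive for three of them and negative for two.

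Below, $M$ is a closed connected orientable $3$-manifold, and a Ricci flow is {\em immortal} if it is smooth and defined for all $t \ge 1$.

\begin{theorem} \label{t1}
If $M$ is of flat, Nil or Sol type then every immortal Ricci flow on $M$ satisfies (\ref{diam}).
\end{theorem}

With the results of Bamler and Lott, this determines the limit.

\begin{corollary} \label{t2}
Let $g(t)$ be an immortal Ricci flow on $M$.
\begin{enumerate}
\item If $M$ is of flat type then $g(t)$ converges exponentially fast to a flat metric.
\item If $M$ is of Nil or Sol type then as $\lambda\to\infty$, the lifts of $\lambda^{-1}g(\lambda t)$ to the universal cover converge, in the pointed sense, to the homogeneous expanding soliton of that type.
\end{enumerate}
\end{corollary}

Thus Ricci flow takes any metric on the $3$-torus, after finitely many surgeries, to a flat metric.

For flows with a local isometric $T^2$-action, (\ref{diam}) is due to Lott and \v{S}e\v{s}um \cite{lott_sesum}, following work of Hamilton \cite[Section 11]{hamilton} and Hamilton--Isenberg \cite{hamilton_isenberg}. Bamler showed that a general flow on these manifolds is close to having such a symmetry when $t$ is large and $t^{-\frac12}\diam(M,g(t))$ is not small. His result comes with no rate, and an error $o(1)$ in the argument for symmetric flows only gives $\diam(M,g(t)) \le t^{\frac12+o(1)}$.

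The two Seifert geometries with hyperbolic base behave differently.

\begin{theorem} \label{t3}
Let $M$ be a principal circle bundle over a closed orientable surface $\Sigma$ of genus at least two, and let $c\subset\Sigma$ be an essential separating simple closed curve. Then there are an immortal Ricci flow on $M$ and a constant $\kappa>0$ such that
\[
\diam(M,g(t)) \ge \kappa \sqrt t \, \log t
\]
for all $t\ge1$. Furthermore, $(M,g(t))$ contains a torus of diameter $O(t^{\frac12-\kappa})$ that is isotopic to the preimage of $c$.
\end{theorem}

Here $M$ has type $H^2\times\R$ if the bundle is trivial, and type $\SL$ otherwise. So the rescaled Ricci flow can split a manifold along an incompressible torus that is not part of its geometric decomposition. The flows in Theorem \ref{t3} are circle invariant. For warped products, Lott and \v{S}e\v{s}um \cite{lott_sesum} proved that the thick part of the rescaled base approaches constant curvature; the theorem shows that the base may nevertheless degenerate. We do not determine exactly which Seifert manifolds carry such flows.

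Our use of volume distortion along worldlines was suggested by the curvature and volume estimates of Kleiner and Lott for singular Ricci flows \cite[Sections 4 and 6]{kleiner_lott}. They use the fact that a neck persists along worldlines over many scales. On each scale the volume distortion along a worldline then has nearly the exponent that it has on the round cylinder, and the product over all scales gives a comparison with the volume at a fixed time. We make a similar comparison at large times. The necks have torus cross-sections, and the volume form is divided by the area of the cross-section. Kleiner and Lott give up an arbitrarily small amount in the exponent, which we cannot afford. The main new point in Theorem \ref{t1} is that torus necks improve at a polynomial rate, so that the losses are summable. Theorem \ref{t3} also rests on a sharp distortion bound, for the area form of $\Sigma$.

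Section \ref{sec2} fixes notation and states the results that we quote. Section \ref{sec3} treats the model flows. The estimates for torus necks are in Section \ref{sec4}, and are used in Section \ref{sec5} to prove Theorem \ref{t1} and Corollary \ref{t2}. Section \ref{sec6}, which is independent of Sections \ref{sec3}--\ref{sec5}, contains the proof of Theorem \ref{t3}.

\section{Notation and terminology} \label{sec2}

A {\em worldline} of a Ricci flow on $M$ is a curve $t\mapsto(p,t)$. Along it, the volume form changes by the Jacobian
\begin{equation} \label{jacobian}
\frac{\dvol_{g(t)}}{\dvol_{g(1)}}(p) = e^{-\int_1^t R(p,t')\,dt'}.
\end{equation}

Let $A=(A_k)_{k\ge0}$ and $B=(B_k)_{k\ge0}$ be sequences of positive numbers. A metric is {\em $A$-controlled} if $|\nabla^k\Rm|\le A_k$ for all $k$. A Ricci flow is $A$-controlled if each of the metrics $t^{-1}g(t)$ is. This property is preserved by the rescaling $g(t)\mapsto\lambda^{-1}g(\lambda t)$.

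\begin{definition} \label{deffib}
A {\em $(\delta,B)$-fibration} of $(M,g)$ is a submersion $f:M\to\R/L\Z$, with $L\ge1$, such that
\begin{itemize}
\item the fibers are connected and have intrinsic diameter at most $\delta$;
\item $|\nabla f|\ge B_0^{-1}$, and $|\nabla^kf|\le B_k$ for all $k\ge1$.
\end{itemize}
\end{definition}

Given $f$, let $\nu=\nabla f/|\nabla f|$ and let $X$ be the shape operator of the fibers, so $Xv=\nabla_v\nu$. Put
\[
H=\tr X, \qquad E=|X|^2.
\]
Note that $E\le(B_0B_2)^2$. Let $a(p)$ be the area of the fiber through $p$, and put
\begin{equation} \label{defL}
\cL=\int_M a^{-1}\,\dvol_g.
\end{equation}
This weighted volume scales like a length. By the coarea formula, it lies between $L/\max|\nabla f|$ and $L/\min|\nabla f|$.

We use three known results. The first is the part of \cite[Corollary 1.2 and Theorem 1.4]{bamler} that we need.

\begin{theorem}[Bamler] \label{bamlerthm}
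Let $g(t)$ be an immortal Ricci flow on $M$.
\begin{enumerate}
\item $\sup_M|\Rm|(\cdot,t)=O(t^{-1})$.
\item Suppose that $M$ is of flat, Nil or Sol type, and let $\eps>0$. Then for each sufficiently large $t$, either $\diam(M,g(t))\le\eps\sqrt t$, or a finite cover of $(M,g(t))$ fibers over the circle with torus fibers of diameter at most $\eps\sqrt t$.
\end{enumerate}
\end{theorem}

The cover and the fibration in (2) may depend on $t$. By (1) and Shi's estimates \cite{shi}, the flow is $A$-controlled on $[2,\infty)$ for some $A$.

The second result is the fibration theorem of Fukaya \cite{fukaya}, in the form \cite[Theorem 2.6]{cfg}, for a circle as the base.

\begin{theorem}[Cheeger--Fukaya--Gromov] \label{cfgthm}
Given $A$ there is some $B$, and given also $\delta>0$ there is some $\eps>0$, for which the following holds. If $(M,g)$ is $A$-controlled and has Gromov--Hausdorff distance at most $\eps$ from $\R/L\Z$, where $L\ge1$, then there is a $(\delta,B)$-fibration $f:M\to\R/L\Z$ with $\frac12\le|\nabla f|\le2$.
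\end{theorem}

The third result is contained in \cite[Theorem 1.2]{lott}.

\begin{theorem}[Lott] \label{lottthm}
The conclusions of Corollary \ref{t2} hold for any immortal Ricci flow on $M$ that has curvature $O(t^{-1})$ and satisfies (\ref{diam}).
\end{theorem}

\section{Invariant solutions} \label{sec3}

This section concerns the flows on which torus necks are modeled. Its main result is Proposition \ref{model}, which enters the proof of Proposition \ref{decay}.

An {\em invariant solution} is a Ricci flow on $\R\times\R^2$, with coordinates $(y,x)$, whose coefficients do not depend on $x$. We define $\nu$, $X$, $H$ and $E$ using $f=y$, and denote differentiation along $\nu$ by a prime. Let $G(y,t)$ be the inner product induced on $\{y\}\times\R^2$. Then $X=\frac12G^{-1}G'$. The connection matrix of the coordinate fields $\D_{x^i}$ in the direction $\nu$ is $X$ itself, so the matrix $X'$ is also the covariant derivative of $X$. The integral curves of $\nu$ are geodesics and the fibers are flat. Hence the Riccati and Gauss equations give
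\begin{equation} \label{riccati}
X'+X^2=-\Rm(\cdot,\nu)\nu, \qquad \ric(\nu,\nu)=-H'-E,
\end{equation}
and the restriction of $\ric$ to the fibers corresponds to the endomorphism $-X'-HX$.

Put $\cD=\D_t-H\nu$. For a function $W$ of $(y,t)$ we have
\[
(\D_t-\Delta)W=\cD W-W''.
\]

\begin{lemma} \label{evolution}
On an invariant solution,
\begin{equation} \label{Eeqn}
\cD E-E''=-2|X'|^2-2E^2.
\end{equation}
If $\xi$ is a fixed nonzero linear form on $\R^2$ and $v=\log|\xi|_G$, then
\begin{equation} \label{veqn}
|\cD v|\le|X'|, \qquad \cD v-v''\ge-E.
\end{equation}
\end{lemma}

\begin{proof}
The Ricci flow equation gives $\D_tG=2G(X'+HX)$, that is, $\cD G=2GX'$. It also gives $\D_t\log|\nabla y|=-H'-E$, so $[\cD,\nu]=-E\nu$ on functions of $(y,t)$. Therefore
\[
\cD X=X''+2(XX'-X'X)-EX.
\]
Multiplying by $2X$ and taking the trace gives (\ref{Eeqn}).

Let $n$ be the unit vector dual to $\xi$. From
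\[
\cD(G^{-1})=-2X'G^{-1}, \qquad (G^{-1})'=-2XG^{-1}
\]
we find $\cD v=-\langle X'n,n\rangle$ and
\[
v''=-\langle X'n,n\rangle+2\left(|Xn|^2-\langle Xn,n\rangle^2\right).
\]
The last term is twice the square of the off-diagonal entry of $X$ in an orthonormal basis containing $n$. It is at most $E$.
\end{proof}

Equation (\ref{Eeqn}), and the resulting bound on $E$ by about $\frac1{2t}$, are in \cite{lott_sesum}. With (\ref{veqn}), that bound shows that $\inf|\xi|_G$ decays no faster than $t^{-\frac12}$. We need a strictly better exponent.

\begin{proposition} \label{model}
Given $A$ and $E_0\ge\frac12$, there are $c_0,\gamma>0$ with the following property. Consider an $A$-controlled invariant solution on a time interval $[1,T]$, on which $|\nabla y|$, $|\nabla y|^{-1}$ and $|\nabla^2y|$ are bounded. Suppose that $E\le E_0$ at time $1$. Then for every linear form $\xi$ on $\R^2$,
\[
\inf_y|\xi|_{G(y,T)}\ \ge\ c_0\,T^{\gamma-\frac12}\,\inf_y|\xi|_{G(y,1)}.
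\]
\end{proposition}

\begin{proof}
We use the following maximum principle. Let $W(y,t)$ be bounded below, and nonnegative at time $1$. Suppose that at each point where $W<0$, either $\cD W\ge W''$ or $\cD W\ge0$. Then $W\ge0$. To see this, put $\rho=\sqrt{1+y^2}+Ct$, with $C$ so large that $\cD\rho>\max(\rho'',0)$. For $\eps>0$, a negative minimum of $W+\eps\rho$ would be attained at a time greater than $1$, and both alternatives are impossible there.

Put $\tau=t-1+\frac1{2E_0}$, so that $0<\tau\le t$. The maximum principle, applied to $\frac1{2\tau}-E$, shows that $z=\tau E$ lies in $[0,\frac12]$. By (\ref{riccati}) and its derivative, $\tau|X'|$ and $\tau^{\frac32}|X''|$ are then bounded in terms of $A$. Hence (\ref{Eeqn}) gives $\tau|\cD z|\le C_1$ for some $C_1=C_1(A)\ge1$.

We may assume that $\inf_y|\xi|_{G(y,1)}>0$. Since the curvature is bounded, $v=\log|\xi|_G$ is bounded below on $[1,T]$. Put $\sigma=\frac1{8C_1}$ and $U=v-\sigma z$. At a point where $\tau|X'|\le\frac18$, we have
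\[
\tau\,\cD U\ge-\tfrac18-\sigma C_1=-\tfrac14.
\]
At a point where $\tau|X'|\ge\frac18$, Lemma \ref{evolution} gives
\[
\tau(\cD U-U'')\ge-z-\sigma z(1-2z)+2\sigma\tau^2|X'|^2\ge-\tfrac12+\tfrac{\sigma}{32},
\]
because $z+\sigma z(1-2z)\le2z(1-z)\le\frac12$. With $\gamma=\frac\sigma{32}$, the maximum principle therefore applies to
\[
W=U-\inf_yU(y,1)+\left(\tfrac12-\gamma\right)\log(2E_0\tau).
\]
As $v-\frac12\le U\le v$ and $\tau \le t$, we can take $c_0=e^{-\frac12}(2E_0)^{-\frac12}$.
\end{proof}

\section{Fiber and volume estimates} \label{sec4}

In this section we follow a fibration along worldlines for a bounded time. We prove two estimates. Proposition \ref{decay} says that its fibers shrink by a definite factor, relative to $\sqrt t$. Proposition \ref{volume} bounds the growth of $\cL$, with the sharp exponent and with an error proportional to the size of the fibers.

Let $g(t)$, $t\in[1,T]$, be an $A$-controlled Ricci flow on $M$, and let $f$ be a $(\delta,B)$-fibration of $(M,g(1))$. We keep $f$ constant along worldlines. Constants $C$, and those implicit in $O(\cdot)$, depend only on $A$, $B$, $T$ and the number of derivatives taken. We assume that $\delta$ is small in terms of $A$, $B$ and $T$. The time derivatives of the metric and of its connection are bounded, along with their covariant derivatives. So there is some $B'=B'(A,B,T)$ such that $f$ is a $(C\delta,B')$-fibration of each $(M,g(t))$.

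\begin{lemma} \label{chart}
For each $p\in M$ there are a lattice $\Lambda\subset\R^2$ and a local diffeomorphism $\Phi:\R\times(\R^2/\Lambda)\to M$, with $\Phi(0,0)=p$, such that:
\begin{enumerate}
\item $\Phi$ maps $\{y\}\times(\R^2/\Lambda)$ diffeomorphically to $f^{-1}(f(p)+y)$.
\item The Euclidean diameter of $\R^2/\Lambda$ is $O(\delta)$.
\item On $\{|y|\le Y\}\times[1,T]$, the coefficients of $\Phi^*g(t)$ and of its inverse are bounded in $C^k$ in terms of $A$, $B$, $T$, $Y$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work at time $1$. Let $F$ be the fiber through $p$. Its second fundamental form is bounded with all derivatives, and hence so is its Gauss curvature $K$. Its area is then $O(\delta^2)$. Since $F$ is orientable, the Gauss--Bonnet theorem shows that it is a torus.

Write the metric of $F$ as $e^{2\varphi}g_0$, with $g_0$ flat and $\varphi(p)=0$. Then $\Delta_F\varphi=-K$. Interior elliptic estimates, applied after pulling back by exponential maps, give
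\[
\|\varphi\|_{C^k}\le C_k(\sup|\varphi|+1).
\]
Also $\sup|\varphi|\le\delta\sup|\nabla\varphi|$. For small $\delta$, it follows that $\varphi$ is bounded in every $C^k$. Identify $(F,g_0,p)$ with $(\R^2/\Lambda,0)$; this gives (2).

Let $\Phi(y,x)$ be the result of flowing $x\in F$ for time $y$ along $\nabla f/|\nabla f|^2$. Then (1) holds. This vector field and the curvature tensor have bounded covariant derivatives, which gives (3) at time $1$. Integrating the Ricci flow equation gives (3) on $[1,T]$.
\end{proof}

We will use Lemma \ref{chart} through the following observation. Suppose that a function on $[-1,1]\times(\R^2/\Lambda)$ is bounded in every $C^k$. Any of its partial derivatives that involves an $x$-variable has mean zero on each torus, and has bounded gradient. By (2), such a derivative is $O(\delta)$.

\begin{proposition} \label{decay}
Given $A$ and $B$, there are $T\ge2$ and $\overline\delta>0$ such that if $\delta\le\overline\delta$, then the fibers of $f$ have intrinsic diameter at most $\frac14\delta$ with respect to $T^{-1}g(T)$.
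\end{proposition}

\begin{proof}
Let $c_0$ and $\gamma$ be the constants of Proposition \ref{model} for $E_0=\frac12+(B_0B_2)^2$. Choose $T\ge2$ with $c_0T^\gamma>15$.

If there is no suitable $\overline\delta$, then there are flows $g_j$ with $(\delta_j,B)$-fibrations, where $\delta_j\to0$, and points $p_j$ whose fibers have $g_j(T)$-diameter greater than $\frac14\sqrt T\,\delta_j$. Let $\Lambda_j$ and $\Phi_j$ be given by Lemma \ref{chart} at $p_j$. After passing to a subsequence, the lifts of $\Phi_j^*g_j$ to $\R\times\R^2$ converge smoothly on compact sets. By the observation above, the limit is an invariant solution. It satisfies the hypotheses of Proposition \ref{model}, since the covariant bounds on the curvature and on the fibrations hold everywhere.

For fixed $(y,t)$, periodicity shows that the induced metrics on $\{y\}\times\R^2$ converge uniformly to $G(y,t)$. So the diameter of the corresponding fiber is $1+o(1)$ times that of the flat torus $(\R^2/\Lambda_j,G(y,t))$.

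If a flat $2$-torus has diameter $d$, and $\lambda^*$ is the least norm of a nonzero element of its dual lattice, then
\begin{equation} \label{dual}
\tfrac12\le\lambda^*d\le1.
\end{equation}
Indeed, the torus has a rectangular fundamental domain with sides $l$ and $1/\lambda^*$, where $l$ is the length of the shortest lattice vector and $l\le\frac2{\sqrt3\,\lambda^*}$. This gives the upper bound. A shortest dual vector defines a Riemannian submersion to a circle of length $1/\lambda^*$, which gives the lower bound.

Let $\xi_j$ be a nonzero element of the dual of $\Lambda_j$ with least $G(0,T)$-norm. By (\ref{dual}), for each fixed $y$ and all large $j$,
\[
|\delta_j\xi_j|_{G(0,T)}\le5\,T^{-\frac12}, \qquad |\delta_j\xi_j|_{G(y,1)}\ge\tfrac13.
\]
A subsequence of $\delta_j\xi_j$ converges to a linear form $\xi$ that satisfies these inequalities for all $y$. Proposition \ref{model} now gives $c_0T^\gamma\le15$, contrary to the choice of $T$.
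\end{proof}

Let $E(\cdot,t)$ and $\cL(t)$ be computed from $f$ and $g(t)$. Put
\[
m(t)=\max\left(0,\ t\max_ME(\cdot,t)-\tfrac12\right).
\]

\begin{proposition} \label{volume}
For all $t\in[1,T]$,
\[
m(t)\le\frac{m(1)}t+C\delta, \qquad \frac{\cL(t)}{\sqrt t}\le e^{m(1)+C\delta}\,\cL(1).
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation} \label{approx}
(\D_t-\Delta)E\le-2E^2+C_2\delta, \qquad \ric(\nu,\nu)=-\nu(H)-E+O(\delta).
\end{equation}
Fix $(p,t)$ and use the chart of Lemma \ref{chart} at $p$. When $\D_tg$ is replaced by $-2\ric$, the quantities
\[
(\D_t-\Delta)E+2E^2 \qquad\text{and}\qquad \ric(\nu,\nu)+\nu(H)+E
\]
become universal smooth functions of the spatial $3$-jet of the metric. For a metric independent of $x$, the first is nonpositive and the second vanishes, by the pointwise computations that gave (\ref{Eeqn}) and (\ref{riccati}). The $3$-jet of $g(y,x,t)$ at the origin lies in a fixed compact set, and is within $O(\delta)$ of the $3$-jet of the metric with coefficients $g(y,0,t)$. This gives (\ref{approx}).

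The function
\[
\overline E(t)=\frac1{2t}+\frac{m(1)}{t^2}+C_2\delta(t-1)
\]
satisfies $\frac{d}{dt}\overline E\ge-2\overline E^2+C_2\delta$, and $E\le\overline E$ at time $1$. By the maximum principle, $E\le\overline E$ on $[1,T]$. The bound on $m(t)$ follows.

We next compute the distortion of $d\mu=a^{-1}\dvol_{g(t)}$ along worldlines. A function with bounded gradient differs by $O(\delta)$ from its average over a fiber. Now $\D_t\log a$ is the fiber average of $\ric(\nu,\nu)-R$. Together with (\ref{jacobian}) and (\ref{approx}), this gives
\[
\D_t\,d\mu=\big(-\ric(\nu,\nu)+O(\delta)\big)\,d\mu=\big(\nu(H)+E+O(\delta)\big)\,d\mu.
\]
By the first variation of area, $\nu(\log a)$ is $|\nabla f|$ times the fiber average of $H/|\nabla f|$, and so equals $H+O(\delta)$. As $\operatorname{div}\nu=H$, we get
\[
\operatorname{div}(a^{-1}H\nu)=a^{-1}\big(\nu(H)+O(\delta)\big).
\]
Integrating the last two equations over $M$, we obtain
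\[
\frac{d}{dt}\log\cL\le\overline E+C\delta.
\]
Integration in $t$ completes the proof.
\end{proof}

The bounds $B'$ deteriorate as $T$ grows, so over long times we will have to change the fibration repeatedly. The next lemma shows that this costs little.

\begin{lemma} \label{change}
Let $(M,g)$ be $A$-controlled. Let $f$ be a $(\delta,B)$-fibration and let $\widehat f$ be a $(\widehat\delta,B)$-fibration, with $\widehat\delta$ arbitrary. If $\delta$ is small in terms of $A$ and $B$, then $\widehat f$ is a $(2\delta,B)$-fibration and
\[
|\widehat E-E|\le C\delta, \qquad \widehat\cL\le e^{C\delta}\cL,
\]
where $C=C(A,B)$.
\end{lemma}

\begin{proof}
Use the chart for $f$ at a point $p$. The lattice $\Lambda$ is generated by vectors of length $O(\delta)$, while the target of $\widehat f$ has length at least one. So $\widehat f\circ\Phi$ lifts to a real valued function on $[-1,1]\times(\R^2/\Lambda)$. Its partial derivatives involving $x$ are $O(\delta)$, and hence its $y$-derivative is bounded away from zero. Its level set through the origin is therefore a graph $y=\zeta(x)$ over $\R^2/\Lambda$, with $\|\zeta\|_{C^2}=O(\delta)$.

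The map $\Phi$ is injective on $\{|y|<\frac12\}$. It sends the graph to a closed surface in a fiber of $\widehat f$, which by connectedness is the whole fiber. Thus the two fibers through $p$ are $(1+C\delta)$-bilipschitz, and the norms of their second fundamental forms at $p$ differ by $O(\delta)$. Since $p$ is arbitrary, all three assertions follow.
\end{proof}

\section{Flat, Nil and Sol manifolds} \label{sec5}

Here we iterate the estimates of Section \ref{sec4} to prove Theorem \ref{t1}.

Let $M$ be of flat, Nil or Sol type. It is enough to prove (\ref{diam}) on a finite cover. All finite covers of $M$ have first Betti number at most three, so we may assume that they all have the same first Betti number as $M$. Put
\[
d(t)=t^{-\frac12}\diam(M,g(t)).
\]

\begin{lemma} \label{circle}
Let $\eps\in(0,1)$. If $t$ is sufficiently large and $d(t)\ge1$, then $(M,t^{-1}g(t))$ has Gromov--Hausdorff distance at most $\eps$ from a circle.
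\end{lemma}

\begin{proof}
We use the metric $t^{-1}g(t)$. By Theorem \ref{bamlerthm}, a finite cover $M'$ fibers over the circle with fibers of diameter at most $\eps$. Since $H^1(M;\mathbb Q)\to H^1(M';\mathbb Q)$ is an isomorphism, some $\alpha\in H^1(M;\Z)$ pulls back to a nonzero multiple of the class of this fibration.

Let $\eta$ be a shortest loop in $M$ with $\alpha(\eta)\ne0$. It is an isometrically embedded circle: a shortcut would divide it into two shorter loops, on one of which $\alpha$ is nonzero. Some iterate of $\eta$ lifts to a loop in $M'$, and that loop meets every fiber. Hence $\eta$ is $\eps$-dense in $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Choose $A$ so that the flow is $A$-controlled on $[2,\infty)$. Let $B$ be given by Theorem \ref{cfgthm}, and $T$ by Proposition \ref{decay}. Let $\delta_*\le1$ be small enough for Propositions \ref{decay} and \ref{volume} to apply, and for Lemma \ref{change} to apply with the bounds that a fibration has acquired by time $T$.

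By Lemma \ref{circle} and Theorem \ref{cfgthm}, there is some $t_*\ge2$ such that whenever $t\ge t_*$ and $d(t)\ge1$, the metric $t^{-1}g(t)$ has a $(\delta_*,B)$-fibration with $|L-2d(t)|\le1$ and $\frac12\le|\nabla f|\le2$. For this fibration,
\begin{equation} \label{Ld}
\tfrac12d(t)\le\cL\le6\,d(t).
\end{equation}

Fix $t\ge t_*$ with $d(t)\ge1$. Let $t_0\in[t_*,t]$ be the smallest number such that $d\ge1$ on $[t_0,t]$. Then $d(t_0)\le\max(1,d(t_*))$. Put $t_k=T^kt_0$, and let $N$ be the largest integer with $t_N\le t$. For $0\le k\le N$, choose a fibration $f_k$ of $t_k^{-1}g(t_k)$ as above. With respect to this metric, let $\delta_k$ be the largest intrinsic diameter of a fiber, let $\cL_k$ be the quantity (\ref{defL}), and let $m_k=\max(0,\max_ME-\frac12)$.

For $k<N$, apply Propositions \ref{decay} and \ref{volume} to $f_k$ and the flow $t_k^{-1}g(t_k\,\cdot)$ on $[1,T]$. Then use Lemma \ref{change} to pass from $f_k$ to $f_{k+1}$. The result is
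\[
\delta_{k+1}\le\tfrac12\delta_k, \qquad m_{k+1}\le\tfrac12m_k+C\delta_k, \qquad \cL_{k+1}\le e^{m_k+C\delta_k}\cL_k,
\]
with $C=C(A)$. Hence $\sum\delta_k\le2$ and $\sum m_k\le2m_0+4C$. As $m_0\le(B_0B_2)^2$, the ratio $\cL_N/\cL_0$ is bounded in terms of $A$, independently of $N$ and $t_0$. By (\ref{Ld}), so is $d(t_N)/d(t_0)$. The curvature bound controls $d(t)/d(t_N)$, because $t\le Tt_N$. Therefore
\[
d(t)\le C'(A)\max(1,d(t_*)). \qedhere
\]
\end{proof}

Corollary \ref{t2} follows from Theorems \ref{t1}, \ref{bamlerthm}(1) and \ref{lottthm}.

\section{Circle bundles} \label{sec6}

In this section we construct the flows of Theorem \ref{t3}.

The idea is as follows. We start with a hyperbolic metric on $\Sigma$ in which $c$ has very small length $\ell$, and make the fibers longer on one side of $c$ than on the other. The logarithm $u$ of the fiber length nearly solves the heat equation. Its gradient stretches the base across $c$. Since the rescaled area form is almost nonincreasing, the base must contract along $c$. In logarithmic time, $\ell$ then decays exponentially for as long as the jump in $u$ persists. But heat crosses the collar at a rate bounded by a power of $\ell$, so the jump persists forever. The collar degenerations of the Teichm\"uller harmonic map flow \cite{rtz} are a related phenomenon.

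We consider circle invariant flows, and put $s=\log t$. After pulling back by a family of equivariant diffeomorphisms, such a flow has the form
\[
g(t)=t\,h(s)+e^{2u(s)}\vartheta(s)^2.
\]
Here $h$ is a metric on $\Sigma$, $u$ is a function on $\Sigma$, and $\vartheta$ is a fixed constant times a connection form. Write $d\vartheta=\sqrt t\,\psi\,\dvol_h$ and $q=e^u\psi$. From now on $R$, $\nabla$, $\Delta$ and all norms refer to $h$. With the diffeomorphisms of \cite[Section 4]{lott}, which are generated by the horizontal lift of the negative gradient of $u$, the equations are
\begin{align}
\D_sh&=-(R+1)h+2\,du\otimes du+q^2h, \label{heq}\\
\D_su&=\Delta u-\tfrac12q^2, \label{ueq}\\
\D_s\psi&=\Delta\psi+2\langle\nabla u,\nabla\psi\rangle+\left(\tfrac12+R+2\Delta u-|\nabla u|^2-q^2\right)\psi. \label{psieq}
\end{align}
Put $P=R+1-|\nabla u|^2$. Then $\D_s\dvol_h=-(P-q^2)\dvol_h$, so $P$ governs the area distortion. It satisfies
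\begin{equation} \label{Peq}
\D_sP=\Delta P-P+P^2+|\nabla u|^4+2(\Delta u)^2+Q,
\end{equation}
where $Q=-\Delta q^2+\langle\nabla u,\nabla q^2\rangle+(1-P)q^2$. For $q=0$ this is the formula of List \cite{list}, in dimension two and after rescaling. The term $Q$ is the variation of $P$ caused by the terms in (\ref{heq}) and (\ref{ueq}) that contain $q$.

The initial data depend on two small parameters $0<\ell_0\le\delta$. Let $h(0)$ have $R=-1$, with $c$ a geodesic of length $\ell_0$. Let $r$ be the signed distance to $c$. Fix a smooth odd nondecreasing function $\chi$ with $\chi=1$ on $[1,\infty)$, and put $u(0)=\delta\chi(r)$. By the collar lemma this is smooth, with $\|u(0)\|_{C^k}\le C_k\delta$. Let $\vartheta(0)$ be a multiple of a connection form with constant curvature, the multiple being so small that $|\psi(0)|\le\ell_0$.

In this section, constants $C$ and $C_k$ are independent of $\delta$, $\ell_0$ and $s$.

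\begin{lemma} \label{apriori}
If $\delta$ is sufficiently small then the flow is immortal, the derivatives of $R$ are bounded by constants $C_k$, and
\begin{gather*}
\|u\|_{C^k}\le C_k\delta, \qquad \|q\|_{C^k}\le C_k\ell_0e^{-s/4}, \qquad q^2\le2\ell_0^2e^{-s/2},\\
-C\delta^2e^{-s/2}\le P\le C\delta^2.
\end{gather*}
\end{lemma}

\begin{proof}
Let $[0,s_1)$ be the largest interval on which the flow exists and
\begin{equation} \label{boot}
|R+1|+|u|+|\nabla u|+|\nabla^2u|+|\psi|+|\nabla\psi|<\tfrac1{100}.
\end{equation}
On this interval the coefficient of $\psi$ in (\ref{psieq}) is at most $-\frac14$. Hence $|\psi|\le\ell_0e^{-s/4}$. This gives the bound on $q^2$, and then (\ref{ueq}) gives $|u|\le\delta+2\ell_0^2$.

By (\ref{boot}), the curvature of $t^{-1}g(t)$ is uniformly bounded. The derivatives of the initial curvature are uniformly bounded as well. Shi's estimates, in the version that uses initial derivative bounds \cite[Chapter 3]{morgan_tian}, then bound all derivatives of the curvature of $t^{-1}g(t)$ on $[0,s_1)$. For this metric, the Killing field $V$ of the circle action satisfies $|\nabla V|\le C|V|$ and $\nabla^2V=\Rm*V$. It follows that all derivatives of $u$, $q$ and $R$ are bounded.

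We can thus regard (\ref{psieq}) and (\ref{ueq}) as linear parabolic equations whose coefficients are bounded in every $C^k$, after pulling back by exponential maps. The Schauder estimates give first $\|\psi\|_{C^k}\le C_k\ell_0e^{-s/4}$ and then $\|u\|_{C^k}\le C_k\delta$.

In particular $|Q|\le C\delta^2e^{-s/2}$. Also $|P|\le\frac12$ by (\ref{boot}), and $|P(0)|\le C\delta^2$. The maximum principle, applied to (\ref{Peq}), gives both bounds on $P$. So the left side of (\ref{boot}) is at most $C\delta$ on $[0,s_1)$. For small $\delta$ this forces $s_1=\infty$.
\end{proof}

The lemma implies that
\begin{equation} \label{pinch}
|R+1|+|\D_sh|\le C\delta^2.
\end{equation}
We may therefore assume that the Gauss curvature of $h$ lies in $[-1,-\frac14]$. Let $c_s$ be the closed geodesic of $h(s)$ that is homotopic to $c$, and let $\ell(s)$ be its length. It is simple and nondegenerate, so it depends smoothly on $s$. Let $\Sigma_+(s)$ and $\Sigma_-(s)$ be the closures of its two sides, labeled so that $\pm u(0)\ge0$ on $\Sigma_\pm(0)$.

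Denote the unit tangent and normal of $c_s$ by $\mathbf t$ and $\mathbf n$. As $c_s$ is a geodesic, (\ref{heq}) gives
\begin{equation} \label{elleq}
\frac{d\ell}{ds}=-\frac12\int_{c_s}\left(P-q^2+(\D_{\mathbf n}u)^2-(\D_{\mathbf t}u)^2\right).
\end{equation}
In view of the lower bound on $P$, it remains to estimate $\nabla u$ along $c_s$. We do this with a barrier built from a displacement function.

\begin{lemma} \label{displacement}
Let $\omega$ be a nontrivial deck transformation of the universal cover $\widetilde\Sigma$, and put $D(p,s)=d_{h(s)}(p,\omega p)$. Then
\[
|\D_s\log D|\le C\delta^2, \qquad |\nabla\log D|\le2,
\]
and $\Delta\log D\ge\frac18$ wherever $D\le\frac12$.
\end{lemma}

\begin{proof}
The function $D$ is smooth since $\widetilde\Sigma$ is a Hadamard surface. The first bound follows from (\ref{pinch}).

The segment from $p$ to $\omega p$ projects to a geodesic loop in $\widetilde\Sigma/\langle\omega\rangle$. Let $\theta$ be the angle between its initial and final tangents. The first variation formula gives $|\nabla D|^2=2-2\cos\theta$.

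If $p$ is on the axis of $\omega$ then $\theta=0$. Otherwise the loop and the projection of the axis bound an annulus $Z$, and $\theta\le\operatorname{area}(Z)$ by Gauss--Bonnet. Let $r$ be the distance to the axis. The gradient of $\log\cosh\frac r2$ has length at most $\frac12$ and vanishes on the axis. By comparison, its Laplacian is at least $\frac14$. Integrating over $Z$ gives $\operatorname{area}(Z)\le2D$. Hence $|\nabla D|\le2D$.

For $v\in T_p\widetilde\Sigma$, let $j_0$ and $j_1$ be the components of $v$ and $\omega_*v$ normal to the segment. Then $\nabla^2D(v,v)$ is the index form of the normal Jacobi field with these boundary values. Since the curvature is at most $-\frac14$,
\[
\nabla^2D(v,v)\ge\frac{(j_0^2+j_1^2)\cosh\frac D2-2j_0j_1}{2\sinh\frac D2}.
\]
As $v$ runs over an orthonormal basis, $j_0^2$ and $j_1^2$ each sum to $1$, and $j_0j_1$ sums to $\cos\theta$. Thus
\[
\Delta D\ge\tanh\frac D4+\frac{|\nabla D|^2}{2\sinh\frac D2}.
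\]
Using $|\nabla D|\le2D$ and $1-\frac z{\sinh z}\le\frac{z^2}6$, we get
\[
\Delta\log D\ge\frac1D\tanh\frac D4-\frac{D^2}6.
\]
The right side is at least $\frac18$ when $D\le\frac12$.
\end{proof}

By the Margulis lemma \cite{bgs}, there is a universal $\mu\in(0,\frac14]$ such that the deck transformations which move a given point by less than $2\mu$ lie in a cyclic group. On $\Sigma$, let $D(p,s)$ denote the length of the shortest loop at $p$ that is freely homotopic to $c$. Its minimum is $\ell(s)$, attained on $c_s$. The class of $c$ is primitive, so on $\{D<2\mu\}$ this function is locally the displacement function of a single deck transformation, which is unique up to inversion. Put $\beta=\frac1{100}$.

\begin{lemma} \label{barrier}
Suppose that $\delta$ is sufficiently small, and that $\ell\le\frac\mu{20}$ on $[0,s]$. Then at points of $\Sigma_\pm(s)$ where $D\le\frac\mu2$,
\[
\left|\frac u\delta\mp1\right|\le2\left(\frac\ell D\right)^\beta+2\ell_0+C\int_0^s\ell(s')^\beta\,ds'.
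\]
\end{lemma}

\begin{proof}
Let $w$ solve $\D_sw=\Delta w$ with $w(0)=u(0)/\delta$. Then $|w|\le1$. By (\ref{ueq}) and Lemma \ref{apriori}, $|u-\delta w|\le2\ell_0^2\le2\delta\ell_0$.

Fix a smooth positive nonincreasing function $\Psi$ that equals $e^{-\beta z}$ for $z\le\log\frac\mu2$ and is constant for $z\ge\log\mu$. Then $b=\ell^\beta\Psi(\log D)$ is smooth on $\Sigma\times[0,s]$. By (\ref{pinch}), $|\D_s\log\ell|\le C\delta^2$. Where $D\le\frac\mu2$, Lemma \ref{displacement} therefore gives
\[
(\D_s-\Delta)b\ge\beta b\left(\tfrac18-4\beta-C\delta^2\right)\ge0.
\]
Elsewhere, the term $-\ell^\beta\Psi'\,\Delta\log D$ is nonnegative and the other terms are $O(\ell^\beta)$. So $(\D_s-\Delta)b\ge-C_3\ell^\beta$ everywhere, and
\[
\overline b=2b+2C_3\int_0^s\ell(s')^\beta\,ds'
\]
is a supersolution of the heat equation.

On $c_s$ we have $\overline b\ge2\ge1\mp w$. On $\Sigma_\pm(0)$, the function $1\mp w(0)$ is at most $1$, and it vanishes at distance more than $1$ from $c$. Within distance $1$ of $c$ we have $D\le e^2\ell_0\le\frac\mu2$, so $\overline b\ge2e^{-2\beta}\ge1$. The maximum principle on the moving domains $\Sigma_\pm(s)$ now gives $0\le1\mp w\le\overline b$.
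\end{proof}

\begin{lemma} \label{gradient}
There are $\eps_0>0$ and $S<\infty$, independent of $\delta$ and $\ell_0$, with the following property. Suppose that $\delta\le\eps_0$, that $s\ge S$, and that
\begin{equation} \label{small}
\max_{[0,s]}\ell+\int_0^s\ell(s')^\beta\,ds'\le\eps_0.
\end{equation}
Then $(\D_{\mathbf n}u)^2-(\D_{\mathbf t}u)^2\ge\frac16\delta^2$ along $c_s$.
\end{lemma}

\begin{proof}
Otherwise there are flows $(h_j,u_j)$ with $\delta_j\to0$, times $s_j\to\infty$ for which the left side of (\ref{small}) tends to zero, and points $p_j\in c_{s_j}$ at which the conclusion fails. Lift to the universal covers, based at lifts of $p_j$, and translate $s_j$ to time $0$. Let $\omega_j$ be the deck transformation representing $c$ whose axis at time $0$ contains the basepoint.

By Lemma \ref{apriori} and (\ref{pinch}), a subsequence of the metrics converges smoothly to the static hyperbolic plane of curvature $-\frac12$, on the time interval $(-\infty,0]$. We can also assume that $u_j/\delta_j$ converges smoothly to a bounded solution $w$ of the heat equation, and that the axes of $\omega_j$ at time $0$ converge to a geodesic $\eta$. Let $r$ be the signed distance to $\eta$.

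Fix a time $s\le0$. The metrics $h_j(s)$ and $h_j(0)$ are $(1+o(1))$-bilipschitz. By the stability of quasigeodesics, the axes of $\omega_j$ for these two metrics are at bounded Hausdorff distance from each other. Any limit of the time-$s$ axes is thus a geodesic at bounded distance from $\eta$, and so equals $\eta$.

Consider a point at bounded signed distance $r_j$ from the time-$s$ axis. By Lemma \ref{displacement}, $\omega_j$ moves all points of the perpendicular from it to the axis by at most $e^{2|r_j|}\ell$, which tends to zero. For large $j$ this perpendicular therefore meets no other lift of the closed geodesic, and the point lies over $\Sigma_+$ or $\Sigma_-$ according to the sign of $r_j$. Nearest point projection to the axis contracts lengths at distance $z$ by at least the factor $\cosh\frac z2$. Hence $D\ge\ell\cosh\frac{|r_j|-1}2$ if $|r_j|\ge1$. Passing to the limit in Lemma \ref{barrier}, we obtain
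\[
|w\mp1|\le Ce^{-\beta|r|/2} \qquad\text{on } \{\pm r>0\}\times(-\infty,0].
\]

The function $w_*=\frac2\pi\arctan\sinh\frac r{\sqrt2}$ is harmonic and obeys the same bound. So $|w-w_*|\le C\Theta$ at all times, where $\Theta=\big(\cosh\frac r{\sqrt2}\big)^{-\beta/2}$. The function $\log\cosh\frac r{\sqrt2}$ has Laplacian $\frac12$ and gradient of length at most $\frac1{\sqrt2}$, so $\Delta\Theta\le-\frac\beta8\Theta$. The maximum principle for bounded solutions on $[s,0]$ gives
\[
|w-w_*|(\cdot,0)\le Ce^{\beta s/8}\,\Theta.
\]
Letting $s\to-\infty$, we find that $w(\cdot,0)=w_*$. Along $\eta$,
\[
(\D_{\mathbf n}w_*)^2-(\D_{\mathbf t}w_*)^2=\frac2{\pi^2}>\frac16,
\]
which contradicts the choice of $p_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
By Lemma \ref{apriori}, we can increase $S$ so that $P-q^2\ge-\frac1{15}\delta^2$ for $s\ge S$. Fix $\delta\le\eps_0$, small enough for the preceding lemmas. If $s\ge S$ and (\ref{small}) holds, then (\ref{elleq}) and Lemma \ref{gradient} give
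\[
\frac{d\ell}{ds}\le-\frac{\delta^2}{20}\,\ell.
\]
On $[0,S]$ we have $\ell\le C\ell_0$, by (\ref{pinch}). So for as long as (\ref{small}) holds,
\begin{equation} \label{elldecay}
\ell(s)\le C_4\,\ell_0\,e^{-\delta^2s/20},
\end{equation}
and the left side of (\ref{small}) is at most $C\delta^{-2}\ell_0^\beta$. Choose $\ell_0\le\delta$ so small that this is less than $\frac12\eps_0$, and that $C_4\ell_0<\mu$. By continuity, (\ref{small}) and (\ref{elldecay}) then hold for all $s\ge0$.

The preimage of $\{D<\mu\}$ in $\widetilde\Sigma$ is a disjoint union of nonempty open sets, one for each lift of $c_s$. As $\widetilde\Sigma$ is connected, $D\ge\mu$ somewhere. Since $D=\ell$ on $c_s$, and $|\nabla\log D|\le2$ where $D\le\mu$, we conclude that
\[
\diam(\Sigma,h(s))\ge\frac12\log\frac\mu{\ell(s)}\ge\frac{\delta^2s}{40}.
\]
The projection from $(M,g(t))$ to $(\Sigma,t\,h(s))$ is a Riemannian submersion. This gives the diameter bound of the theorem, with $\kappa=\frac{\delta^2}{40}$. Finally, the circle fibers have bounded length because $u$ is bounded. The torus over $c_s$ thus has diameter at most $\sqrt t\,\ell(s)+O(1)$, which is $O(t^{\frac12-\kappa})$ by (\ref{elldecay}).
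\end{proof}

\end{document}
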